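\documentclass[11pt]{amsart}

\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}

\title[A quantitative Caffarelli--Gidas--Spruck theorem]{A Quantitative Caffarelli--Gidas--Spruck Theorem for the Fractional Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35R11, 35B06, 35B33, 35B35, 35B53}
\keywords{Fractional Laplacian, quantitative symmetry, Caffarelli--Gidas--Spruck theorem, infinite energy, Pohozaev identity, stability}

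\begin{document}

\begin{abstract}
We prove a quantitative classification of the positive solutions of
\[
(-\Delta)^su=k(x)u^{\frac{n+2s}{n-2s}}\quad\text{in }\mathbb R^n,\qquad 0<s<\tfrac n2,
\]
which assumes neither decay nor finite energy. Every bounded solution satisfies
\[
\Big\|u-\sum\nolimits_iU_i\Big\|_{L^\infty}\le C(n,s)\,\|k-1\|_{L^\infty}\|u\|_{L^\infty},
\]
where the $U_i$ are weakly interacting standard bubbles, possibly infinitely many. The linear rate is optimal. For solutions that need not be bounded, smallness of $\int|k-1|u^{2n/(n-2s)}$ makes the ratio $u/\sum_iU_i$ uniformly close to $1$, again at the optimal rate. This fails if the $L^1$ norm of $k-1$ is replaced by any $L^r$ norm with $r>1$. To our knowledge these results are new also for the Laplacian. The main tool is a Pohozaev inequality for towers of bubbles whose error does not grow with the length of the tower.
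\end{abstract}
\maketitle

\section{Introduction}

The method of moving planes has produced two kinds of symmetry theorems for positive solutions. The first concerns bounded domains and starts with the theorem of Gidas, Ni and Nirenberg in a ball \cite{GNN79}. The second concerns the whole space. For the critical equation, the classification in \cite{GNN79,GNN81} needed a decay condition. Caffarelli, Gidas and Spruck \cite{CGS89} removed it and showed that every positive solution is a standard bubble. See \cite{CL91} for a shorter proof and \cite{CLO06,Li04} for the fractional Laplacian. The theorem in the ball has been made quantitative by Ciraolo, Cozzi, Perugini and Pollastro \cite{CCPP24} for the Laplacian, and by Shen and Xie \cite{SX26} for the fractional Laplacian. They bound the asymmetry of a solution by a power of a zero-order defect of the coefficient, and only the sup norm of the solution has to be normalized.

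Here we prove a theorem of this type in the whole space, with the optimal power. We keep the main feature of \cite{CGS89}: nothing is assumed at infinity.

\subsection{The model problem and the solution class}
Let $n\ge1$ and $0<s<n/2$, and put
\[
a:=\frac{n-2s}2,\qquad p:=\frac{n+2s}{n-2s},\qquad\gamma:=\frac{2s}n=\frac{p-1}{p+1}.
\]
We consider
\begin{equation}\label{eq:main}
(-\Delta)^su=k(x)u^p,\qquad u>0\qquad\text{in }\R^n,
\end{equation}
where $k$ is measurable and $\Lambda^{-1}\le k\le\Lambda$ for some $\Lambda\ge1$. Let $G(x)=c_{n,s}|x|^{-2a}$ be the fundamental solution and write $Ig:=G*g$. A \emph{solution} of \eqref{eq:main} is a positive continuous function with $u=I(ku^p)$. For $s\le1$ this includes every positive continuous distributional solution. Indeed, the Riesz decomposition \cite{Lan72} gives $u=I(ku^p)+c$ with $c\ge0$, and $c>0$ would make the integral diverge.

For $P=(z,\lambda)\in\R^n\times(0,\infty)$, the \emph{bubble} with center $z$ and scale $\lambda$ is
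\[
U_P(x):=c_0\Big(\frac{\lambda}{\lambda^2+|x-z|^2}\Big)^a,
\]
where $c_0$ is chosen so that $U_P=I(U_P^p)$. The \emph{interaction} of two bubbles is
\[
q(P,P'):=\int_{\R^n}U_P^p\,U_{P'}\,dx=q(P',P).
\]
For a family $\{P_i\}$ we write $U_i=U_{P_i}$ and $q_{ij}=q(P_i,P_j)$. Sums and maxima over the empty family are $0$.

The first theorem describes all bounded solutions.

\begin{theorem}[Quantitative classification]\label{thm:main}
Let $0<\varepsilon\le1/2$, let $\|k-1\|_{L^\infty}\le\varepsilon$, and let $u$ be a bounded solution of \eqref{eq:main}. Then there is an at most countable family of bubbles such that $\sum_iU_i\le2u$,
\begin{equation}\label{eq:mainest}
\Big\|u-\sum_iU_i\Big\|_{L^\infty(\R^n)}+\Big\|u-\max_iU_i\Big\|_{L^\infty(\R^n)}\le C\varepsilon\,\|u\|_{L^\infty(\R^n)},
\end{equation}
and $\sum_{j\ne i}q_{ij}\le C\varepsilon$ for every $i$. The constant $C$ depends only on $n$ and $s$.
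\end{theorem}

For every $\varepsilon$ there are solutions that do not tend to zero at infinity, so infinite families cannot be avoided (Proposition~\ref{prop:nodecay}). The linear rate cannot be improved (Proposition~\ref{prop:power}).

To read the theorem as a symmetry statement, we use the defect of \cite{CCPP24,SX26} in the ball $B(z,\rho)$, $0<\rho\le\infty$:
\[
\mathcal D(u;z,\rho):=\sup_{0<r<\rho}\osc_{\partial B(z,r)}u+\sup_{|\xi|=1}\ \sup_{0\le r<r'<\rho}\bigl(u(z+r'\xi)-u(z+r\xi)\bigr)_+.
\]

\begin{corollary}\label{cor:radial}
Let $\varepsilon>0$ and $\osc_{\R^n}k\le\varepsilon$. Let $u\le C_0$ be a solution of \eqref{eq:main} with $u(x_0)\ge1/C_0$. Then there is a point $z$ with $|z-x_0|\le C$ and
\[
\mathcal D\bigl(u;z,c\,\varepsilon^{-1/(n-2s)}\bigr)\le C\varepsilon.
\]
If moreover $u(x)\le C_0(1+|x|)^{-\nu}$ with $0<\nu\le\frac{n-2s}2$, then
\[
\mathcal D(u;z,\infty)\le C\varepsilon^{\nu/(n-2s-\nu)}.
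\]
The constants $c,C>0$ depend only on $n,s,\Lambda,C_0$ and $\nu$.
\end{corollary}

In particular, the slow decay $u\le C_0(1+|x|)^{-(n-2s)/2}$ already gives a linear estimate on all of $\R^n$.

Theorem~\ref{thm:main} does not see the part of the solution below the height $\varepsilon\|u\|_{L^\infty}$. The second theorem uses an integral defect and describes the solution at all heights. It needs no bound on $u$.

\begin{theorem}\label{thm:integral}
There are $\delta_0,C>0$, depending only on $n,s,\Lambda$, with the following property. Let $0<\delta\le\delta_0$, and let $u$ be a solution of \eqref{eq:main} with
\begin{equation}\label{eq:delta}
\int_{\R^n}|k-1|\,u^{p+1}\,dx\le\delta.
\end{equation}
Then there is a nonempty, at most countable family of bubbles such that
\begin{equation}\label{eq:relative}
\Big|u-\sum_iU_i\Big|\le C\delta^{2s/n}\sum_iU_i\qquad\text{in }\R^n,
\end{equation}
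and, for every $i$,
\begin{equation}\label{eq:linear}
\int_{\R^n}U_i\,|ku^p-U_i^p|\,dx+\sum_{j\ne i}q_{ij}\le C\delta.
\end{equation}
\end{theorem}

The energy $\int u^{p+1}$ may be infinite. The exponent $2s/n$ is optimal. The norm in \eqref{eq:delta} is optimal too: for $1<r\le\infty$, solutions with $\|k-1\|_{L^r(u^{p+1}dx)}\to0$ may converge to a positive function that is not a bubble (Proposition~\ref{prop:Lr}).

\subsection{Quantitative symmetry in the whole space}
For solutions of bounded energy, stability goes back to Struwe \cite{Str84}. Sharp rates in the energy norm are due to Ciraolo, Figalli and Maggi \cite{CFM18}, Figalli and Glaudo \cite{FG20}, and Deng, Sun and Wei \cite{DSW25}. Fractional orders are treated in \cite{Ary23,CKW24}, and pointwise descriptions at bounded energy are developed in \cite{DHR04}. The constants in these works depend on the number of bubbles. For regular coefficients, the behavior near a concentration point is the subject of the blow-up analysis in \cite{CLin97,JLX14,Li95}.

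Ding and Ni \cite{DN85} showed that arbitrarily small perturbations of $k\equiv1$ admit solutions of infinite energy. This is why the energy space has been regarded as the natural setting for closeness to bubbles; see the discussion in \cite{ACG26}. The closest earlier work outside that setting is by Ciraolo, Cozzi and Gatti \cite{CCG25}, for $s=1$. For non-energy solutions obeying two-sided power bounds at infinity, they control the asymmetry by a small unspecified power of $\osc k$. Under the bound $u\le C_0(1+|x|)^{2-n}$ they obtain a logarithmic modulus. They allow more general nonlinearities than we do. For the critical power, Theorem~\ref{thm:main} needs no condition at infinity, has the sharp rate, and covers every order.

We do not move planes, because the solutions have no global center. We compare the forces acting on the bubbles, in the spirit of Bahri \cite{Bah89} and of the Pohozaev arguments in \cite{Li95}. Invariance under dilations says that the pull of the larger bubbles on a given one is at most the pull of the smaller ones, up to the defect and a nonlinear error. The obstruction is that these errors add up along a tower of nested bubbles, whose length is not controlled. Lemma~\ref{lem:tower} removes it by dilating a whole tower at once, after a regularization that requires no smoothness of $k$. The bubbles form a forest, which we cut into towers by following heavy children, a device borrowed from \cite{ST83}. A slightly convex comparison function then absorbs the remaining errors.

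Our potential estimates use Hedberg's splitting \cite{Hed72} and the Fefferman--Phong inequality. Green representations and scale-invariant Morrey bounds also replace energy bounds in J.~Li's recent work \cite{JLi26} on exact solutions of the CR Yamabe equation.

\subsection{Generalization}
Since $k$ is only measurable, both theorems apply to nonseparable equations $(-\Delta)^su=F(x,u)$, with $k:=F(x,u)/u^p$. Since we work with the integral equation, they also cover the orders $s>1$ arising for the $Q$-curvature. For $s=1$, the integral in \eqref{eq:delta} is a multiple of the $L^1$ distance between the scalar curvature of $u^{4/(n-2)}dx^2$ and a constant. Then \eqref{eq:relative} says that this metric is $(1+C\delta^{2/n})$-bi-Lipschitz to the metric of a sum of bubbles, whatever its volume.

We do not treat nonlinearities far from the critical power, or the Dirichlet problem of \cite{SX26}. Our constants are not explicit, because two steps use compactness.

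Section~2 contains the potential estimates, the selection of the bubbles, the Pohozaev inequality for towers and an estimate in the necks. Section~3 proves the results stated above. Section~4 gives two consequences and the examples.

\section{Preliminaries}

From now on $u$ is a solution and $f:=ku^p$, so that $u=If$. Integrals without a domain are over $\R^n$, and $tB$ is the ball concentric with $B$ and $t$ times as large. The constants $c,C$ and those implicit in $\simeq$ depend only on $n,s,\Lambda$. We shall fix small parameters $\kappa$ and $\eta$, in this order. Until the end of a proof, $c$ and $C$ do not depend on them.

\subsection{Potential estimates}
Let $d$ be the hyperbolic distance on $\R^n\times(0,\infty)$, and let $S:=q(P,P)$. For $P=(z,\lambda)$ and $P'=(z',\lambda')$ we have the standard estimates
\begin{equation}\label{eq:q}
q(P,P')\simeq\Big(\frac{\lambda\lambda'}{\lambda^2+\lambda'^2+|z-z'|^2}\Big)^a,\qquad U_{P'}\le\exp\bigl(a\,d(P,P')\bigr)U_P.
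\end{equation}
The interaction is a continuous function of $d(P,P')$, and it is less than $S$ for $P\ne P'$ by H\"older's inequality. From \eqref{eq:q},
\begin{equation}\label{eq:outer}
U_{P'}\le C\lambda^{-a}q(P,P')\ \text{ in }B(z,\lambda),\qquad\text{if }\lambda'\ge\lambda/8\ \text{ or }\ |z'-z|\ge9\lambda/8.
\end{equation}
Define
\[
\Phi(P):=\int U_Pf=\int U_P^pu.
\]
The inequality $G(x-y)\ge cU_P(x)U_P(y)$ gives
\begin{equation}\label{eq:lower}
u\ge c\,\Phi(P)U_P,\qquad U_{P'}\ge c\,q(P,P')U_P.
\end{equation}
Inserting the first bound in the definition of $\Phi$ gives $\Phi\ge c\Phi^p$. Hence
\begin{equation}\label{eq:morrey}
\Phi\le C,\qquad\int_{B(z,r)}f\le Cr^a\Phi(z,r)\le Cr^a.
\end{equation}
Sums over $r$ run over the dyadic numbers. For $g\ge0$ and $H,\epsilon>0$ we have
\begin{equation}\label{eq:dyadic}
Ig(x)\simeq\sum_rr^{-2a}\int_{B(x,r)}g,\qquad\sum_rr^{-2a}\min\{H^pr^n,\epsilon^pr^a\}\le C\epsilon^{p-1}H.
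\end{equation}

\begin{lemma}\label{lem:hedberg}
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item Let $g\ge0$ and $0\le F\le Ig$. If the sets $E_r\subset B(x,r)$ satisfy $\|F\|_{L^{p+1}(E_r)}\le\epsilon$, then $\sum_rr^{-2a}\int_{E_r}F^p\le C\epsilon^{p-1}Ig(x)$. In particular, $I(F^p)\le C\|F\|_{L^{p+1}}^{p-1}Ig$.
\item If $|h|\le CU_P^p$, then $I|h|\le C\bigl(\int U_P|h|\bigr)^\gamma U_P$.
\item For any countable family of bubbles, $w:=\sum_jU_j-\max_jU_j$ satisfies $\|w\|_{L^{p+1}}^2\le C\sum_{j\ne l}q_{jl}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) In $B(x,r)$ we have $F\le F_1+F_2$, where
\[
F_1:=\min\{F,I(g\one_{B(x,2r)})\},\qquad F_2:=\min\{F,CIg(x)\}.
\]
Put $m:=\int_{B(x,2r)}g$. The weak-type bound for $I$ and Chebyshev's inequality give
\[
|\{F_1>t\}\cap E_r|\le C\min\bigl\{(m/t)^{(p+1)/2},(\epsilon/t)^{p+1}\bigr\}.
\]
Since $\frac{p+1}2<p<p+1$, it follows that $\int_{E_r}F_1^p\le C\epsilon^{p-1}m$. By H\"older's inequality, $\int_{E_r}F_2^p\le C\min\{Ig(x)^pr^n,\epsilon^pr^a\}$. Now use \eqref{eq:dyadic}.

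(ii) Apply (i) to $F=|h|^{1/p}\le CU_P$.

(iii) By monotone convergence we may assume that the family is finite. For each $j$ we have $w\le\sum_{l\ne j}U_l$, so (i) gives $I(w^p)\le C\|w\|_{L^{p+1}}^{p-1}\sum_{l\ne j}U_l$. Therefore
\[
\int w^{p+1}\le\sum_j\int w^pU_j=\sum_j\int I(w^p)U_j^p\le C\|w\|_{L^{p+1}}^{p-1}\sum_{j\ne l}q_{jl}.\qedhere
\]
\end{proof}

We use two published results. The first is the Fefferman--Phong inequality \cite{Fef83}, in the form given for Riesz potentials in \cite[Theorem~1]{SW92}. It states that for $1<m\le n/(2s)$ and $V\ge0$,
\[
\int V|(-\Delta)^{-s/2}\varphi|^2\le C\sup_{y,t}\Big(t^{2sm-n}\int_{B(y,t)}V^m\Big)^{1/m}\int\varphi^2.
\]
We take $m=p/(p-1)$, for which $2sm-n=-a$, and compose the operator with its adjoint.

\begin{proposition}\label{prop:FP}
If $V\ge0$ and $\int_{B(y,t)}V^{p/(p-1)}\le\epsilon t^a$ for all balls, then
\[
\int V|I(V\varphi)|^2\le C\epsilon^{2(p-1)/p}\int V\varphi^2.
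\]
\end{proposition}

The second is the exact classification \cite{CLO06,Li04}.

\begin{proposition}\label{prop:CLO}
Every positive $v\in L^{p+1}_{\rm loc}(\R^n)$ with $v=I(v^p)$ is a bubble.
\end{proposition}

\subsection{The bubbles of a solution}
Put $e(P):=\int U_P|f-U_P^p|$. We call $P$ \emph{round} if $e(P)\le\eta$ and $\nabla\Phi(P)=0$. Let $\{P_i=(z_i,\lambda_i)\}_{i\in\cI}$, $\cI\subset\mathbb N$, be a maximal family of round points with mutual distances at least $1$. Write
\begin{gather*}
e_i:=e(P_i),\qquad B_i:=B(z_i,\lambda_i),\qquad\Omega_i:=\{u\le\tfrac32U_i\},\\
w_i:=I(f\one_{\Omega_i}),\qquad\cN:=\R^n\setminus\bigcup_i\Omega_i.
\end{gather*}
We also fix positive numbers $\delta_i\ge\int|k-1|U_i^{p+1}$, to be specified later.

\begin{lemma}\label{lem:round}
If $\eta$ is small, the following hold.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $q_{ij}\le C\eta$ for $i\ne j$. For each $\rho$, only finitely many $i$ have $|z_i|+\lambda_i\le\rho$.
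\item $\int_{\Omega_i^c}U_i^{p+1}\le Ce_i^{1+\gamma}$, $\ \int_{\Omega_i^c}U_if\le Ce_i$, and $\ |w_i-U_i|\le I|f\one_{\Omega_i}-U_i^p|\le Ce_i^\gamma U_i$.
\item The sets $\Omega_i$ are disjoint, and $u\ge\frac9{10}\sum_iU_i$. Moreover, $\sum_{j\ne i}q_{ij}\le Ce_i$ and $\sum_iq(P,P_i)\le2\Phi(P)$ for every $P$.
\item $e_i\le C\delta_i+C\int_{\{u>2U_i\}}U_if$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $|\Phi(P_j)-S|\le\eta$ and $|\Phi(P_j)-q_{ij}|\le\exp(a\,d(P_i,P_j))\eta$, whereas $q_{ij}\le S-c$. Hence $\exp(a\,d(P_i,P_j))\ge c/\eta$, which gives $q_{ij}\le C\eta$. By \eqref{eq:lower}, $u(z_i)\ge c\lambda_i^{-a}$. Local finiteness follows, since $u$ is continuous and the $P_i$ are separated.

(ii) Drop the index. Put $g:=f-U^p$ and $\zeta:=\min\{1,|u-U|/U\}$. As $u-U=Ig$, we have $\int U^{p+1}\zeta\le e$. By Lemma~\ref{lem:hedberg}(ii),
\begin{equation}\label{eq:quad}
\int U^{p+1}\zeta^2\le\int I(U^p\zeta)|g|\le Ce^{1+\gamma}.
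\end{equation}
Since $\zeta\ge1/2$ on $\Omega_i^c$, the first two bounds follow. The third is Lemma~\ref{lem:hedberg}(ii).

(iii) On $\Omega_i\cap\Omega_j$ we have $f\le C\min\{U_i,U_j\}^p$. So $I(f\one_{\Omega_i\cap\Omega_j})\le Cq_{ij}^\gamma U_i$, and
\[
u\ge w_i+w_j-C\eta^\gamma U_i\ge\tfrac9{10}(U_i+U_j).
\]
A point of $\Omega_i\cap\Omega_j$ would satisfy $u\le\frac34(U_i+U_j)$, so there is none. Thus $u\ge\sum w_i\ge\frac9{10}\sum U_i$, which gives the bound for $\sum_iq(P,P_i)$. Finally, $q_{ij}\le2\int U_i^pw_j=2\int_{\Omega_j}U_if$, and we sum over $j\ne i$.

(iv) Consider $Tg:=pU^{p-1}Ig$ on $L^1(U\,dx)$. After stereographic projection, $T$ is a convolution on the sphere with an integrable kernel, so it is compact. By the Funk--Hecke formula (see \cite{FL12}), it acts on spherical harmonics of degree $l$ as multiplication by $p\prod_{m=0}^{l-1}\frac{m+a}{m+n-a}$. This number equals $1$ only for $l=1$. The condition $\nabla\Phi(P_i)=0$ says that $g=f-U^p$ has no component of degree one. Hence $e\le C\int U|g-Tg|$. Now $g-Tg=ku^p-U^p-pU^{p-1}(u-U)$. Its modulus is at most $C(|k-1|+\zeta^2)U^p$ where $u\le2U$, and at most $Cf$ elsewhere. We conclude by \eqref{eq:quad}, absorbing $Ce^{1+\gamma}$.
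\end{proof}

Given $\kappa$, choose $R_1$ so that $q(P,P')\ge\kappa/2$ implies $d(P,P')\le R_1-2$. A point $P$ is \emph{bad} if $\Phi(P)\ge\kappa$ and $d(P,P_i)>R_1$ for all $i$. We take $\eta^\gamma\le\kappa$, and $\eta$ so small that, by \eqref{eq:q} and Lemma~\ref{lem:round}(ii),
\begin{equation}\label{eq:thin}
\int_{\cN}U_Pf\le\kappa\qquad\text{whenever $P$ is not bad.}
\end{equation}
A ball $B(z,r)$ is \emph{clean} if no point $(y,t)$ with $y\in B(z,r)$ and $t\le r$ is bad.

\subsection{A Pohozaev inequality for towers}
The constants in the next lemma do not depend on the number of elements of $\Gamma$.

\begin{lemma}\label{lem:tower}
Let $\Gamma\subset\cI$ be finite and nonempty, and suppose that $|z_i-z|\le\lambda_i$ for all $i\in\Gamma$. Put $L:=(x-z)\cdot\nabla+a$ and
\[
\sigma:=\sum_{i\in\Gamma}U_i,\quad\Omega:=\{u\le2\sigma\},\quad M:=\int_{\Omega^c}\sigma f,\quad E:=\max_{i\in\Gamma}e_i,\quad\delta_\Gamma:=\sum_{i\in\Gamma}\delta_i.
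\]
Then $I(f\one_\Omega)\le C\sigma$, and
\begin{equation}\label{eq:pohozaev}
\Big|\int_{\Omega^c}(L\sigma)f\Big|\le C\delta_\Gamma+CE^\gamma M,\qquad\int_{\Omega^c}\sigma^{p+1}\le CE^\gamma(M+\delta_\Gamma).
\end{equation}
\end{lemma}

\begin{proof}
Assume $z=0$. By \eqref{eq:q} and Lemma~\ref{lem:round}(i), any two of the scales $\lambda_i$, $i\in\Gamma$, differ by a factor of at least $2$. Hence $\sigma\le C\max_\Gamma U_i\le C|x|^{-a}$. In particular $I(\sigma^p)\le C\sigma$ and $\int|k-1|\sigma^{p+1}\le C\delta_\Gamma$. Write
\[
\phi:=f\one_\Omega\le C\sigma^p,\qquad\nu:=f\one_{\Omega^c},\qquad\phi_0:=\sum_{i\in\Gamma}U_i^p.
\]

\emph{Step I: three small functions.} We claim that
\begin{equation}\label{eq:small}
I|F|\le CE^\gamma\sigma\quad\text{for}\quad F=\phi-\phi_0,\quad F=\sigma^p-\phi_0,\quad F=\sigma^{p-1}\min\{\sigma,|u-\sigma|\}.
\end{equation}
Let $V_i$ be the set where $U_i=\max_\Gamma U_j$, and put $\sigma_i:=\sigma-U_i$. On $V_i$ each of these functions is bounded by $CU_i^p$, and also by
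\[
C\bigl(|f-U_i^p|+U_i^p\one_{\Omega_i^c}+U_i^{p-1}\sigma_i+U_i^{p-1}|u-U_i|\bigr).
\]
By Lemma~\ref{lem:round}, $\int_{V_i}U_i|F|\le Ce_i$. So $I(|F|\one_{V_i})\le CE^\gamma U_i$ by Lemma~\ref{lem:hedberg}(ii), and we sum over $i$.

\emph{Step II: regularization.} Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. For small $\ell>0$, split $I=I_0+I_1$, where $I_0$ has the kernel
\[
G(x-y)\,\chi\Big(\frac{|x-y|^2}{\ell^2|x||y|}\Big).
\]
Both kernels are symmetric, nonnegative and homogeneous of degree $-2a$. The first is supported where $|x-y|\le2\ell|x|$, and $\sigma^{p-1}\le C|x|^{-2s}$. Hence
\[
I_0(\sigma^p)\le C\ell^{2s}\sigma,\qquad|LI_1h|\le C_\ell\,I|h|.
\]
The number $\ell$ is fixed small, depending only on $n,s,\Lambda$. Then $v\mapsto I_0(v^p)+I_1\phi$ is a contraction on a set $\{0\le v\le C\sigma\}$, for the norm $\sup|v|/\sigma$. Let $v$ be its fixed point:
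\begin{equation}\label{eq:v}
v=I_0(v^p)+I_1\phi.
\end{equation}
Write $h_t(x):=t^ah(tx)$. By homogeneity, $v_t=I_0(v_t^p)+(I_1\phi)_t$. The contraction property gives $|v_t-v|\le C|t-1|\sigma$ for $t$ near $1$. So $Lv=\partial_tv_t|_{t=1}$ exists almost everywhere, $|Lv|\le C\sigma$, and
\begin{equation}\label{eq:Lv}
Lv=I_0\psi+LI_1\phi,\qquad\psi:=pv^{p-1}Lv.
\end{equation}
We compare \eqref{eq:v} and \eqref{eq:Lv} with the identities
\[
\sigma=I_0\phi_0+I_1\phi_0,\qquad L\sigma=I_0\Big(p\sum_\Gamma U_i^{p-1}LU_i\Big)+LI_1\phi_0.
\]
Since $|LU_i|\le CU_i$, we have $|\sigma^{p-1}L\sigma-\sum_\Gamma U_i^{p-1}LU_i|\le C(\sigma^p-\phi_0)$. Thus \eqref{eq:small} and the smallness of $I_0$ give, first for $v$ and then for $Lv$,
\begin{equation}\label{eq:vclose}
|v-\sigma|+|Lv-L\sigma|\le CE^\gamma\sigma.
\end{equation}
In particular $\frac12\sigma\le v\le\frac32\sigma$. Put $g:=\phi-v^p$ and $\zeta:=\min\{1,|u-v|/\sigma\}$. Then $\zeta\ge\frac12$ on $\Omega^c$. By \eqref{eq:small} and \eqref{eq:vclose},
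\begin{equation}\label{eq:gsmall}
I|g|+I(\sigma^p\zeta)\le CE^\gamma\sigma.
\end{equation}

\emph{Step III: integral bounds.} From \eqref{eq:v},
\begin{equation}\label{eq:uv}
v=I(v^p)+I_1g,\qquad u-v=I_0g+I\nu.
\end{equation}
Let $\mathcal R:=g-pv^{p-1}(u-v)$. Considering $\Omega$ and $\Omega^c$ separately, we find
\[
|g|\le C|k-1|\sigma^p+C\sigma^{p-1}|u-v|,\qquad|\mathcal R|\le C|k-1|\sigma^p+C\sigma^{p-1}\zeta|u-v|,
\]
with $C$ independent of $\ell$. By \eqref{eq:uv}, $\int\sigma^p|u-v|\le C\ell^{2s}\int\sigma|g|+CM$. Therefore $\int\sigma|g|\le C(\delta_\Gamma+M)$. Using \eqref{eq:gsmall} and \eqref{eq:uv} again,
\[
\int\sigma^p\zeta|u-v|\le\int I(\sigma^p\zeta)(|g|+\nu)\le CE^\gamma(\delta_\Gamma+M).
\]
This proves the second inequality in \eqref{eq:pohozaev}. It also gives $\int\sigma|\mathcal R|\le C\delta_\Gamma+CE^\gamma M$.

\emph{Step IV: the identity.} The integrals $\int v_t^{p+1}$ and $\int v_t^pI(v_t^p)$ do not depend on $t$. Differentiating at $t=1$ gives $\int\psi v=\int\psi I(v^p)=0$. By \eqref{eq:uv}, $\int\psi I_1g=0$. Homogeneity gives $I_1\psi=LI_1(v^p)$, so $I\psi=Lv-LI_1g$ by \eqref{eq:Lv}. Consequently
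\[
\int Lv\,(g-\mathcal R)=\int\psi(u-v)=\int\psi\,I(g+\nu)=\int(Lv-LI_1g)(g+\nu).
\]
That is,
\[
\int(Lv)\,\nu=-\int(Lv)\,\mathcal R+\int(LI_1g)(g+\nu).
\]
By Step III and \eqref{eq:gsmall}, the right-hand side has modulus at most $C\delta_\Gamma+CE^\gamma M$. By \eqref{eq:vclose}, replacing $Lv$ with $L\sigma$ on the left costs at most $CE^\gamma M$.
\end{proof}

\subsection{The estimate in the necks}

\begin{lemma}\label{lem:neck}
Let $B=B(z,r)$ and suppose that $2B$ is clean. Let $\cJ\subset\cI$ be finite with $\sum_\cJ e_j\le1$. Let $K\subset2B$, and let $b$ be a function with $I(f\one_K)+r^{-a}\Phi(z,r)\le b$ in $2B$. For $0\le t\le1$ put
\[
N_t:=(2-t)B\setminus\Big(K\cup\bigcup_{j\in\cJ}\bigl(\Omega_j\cup(12+t)B_j\bigr)\Big).
\]
If $N_0\subset\cN$, then
\[
\int_{N_1}u^{p+1}\le C\Big(\sum_{j\in\cJ}e_j\Big)^{1+\gamma}+C\int_{N_0}b^{p+1}.
\]
\end{lemma}

\begin{proof}
Put $F:=b+\sum_\cJ U_j$, and let $t<t'$. At points of $N_{t'}$, the part of $f$ outside $(2-t)B$ has potential at most $C(t'-t)^{-2a}r^{-a}\Phi(z,r)$. By \eqref{eq:morrey}, the part in $(12+t)B_j$ has potential at most $C(t'-t)^{-2a}U_j$. Also $w_j\le2U_j$. Hence
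\[
u\le I(f\one_{N_t})+C(t'-t)^{-2a}F\qquad\text{in }N_{t'}.
\]
Let $V:=ku^{p-1}\one_{N_0}$. Then $V^{p/(p-1)}\le Cf\one_{\cN\cap2B}$. Since $2B$ is clean, \eqref{eq:thin} shows that Proposition~\ref{prop:FP} applies with $\epsilon=C\kappa$. Put $J(t):=\int_{N_t}Vu^2$, which is finite. For small $\kappa$, Proposition~\ref{prop:FP} with $\varphi=u\one_{N_t}$ and Young's inequality give
\[
J(t')\le\tfrac14J(t)+\tfrac12J(t')+C(t'-t)^{-2n}\int_{N_0}F^{p+1}.
\]
Iterating along $t=\rho^m$, $m\ge0$, where $\rho<1$ and $\rho^{-2n}<2$, we obtain $J(1)\le C\int_{N_0}F^{p+1}$. Finally, Lemmas~\ref{lem:hedberg}(iii) and~\ref{lem:round} give
\[
\int_{N_0}\Big(\sum_\cJ U_j\Big)^{p+1}\le C\sum_\cJ\int_{\Omega_j^c}U_j^{p+1}+C\Big(\sum_\cJ e_j\Big)^{\frac{p+1}2}\le C\Big(\sum_\cJ e_j\Big)^{1+\gamma},
\]
because $\frac{p+1}2\ge1+\gamma$.
\end{proof}

\section{Approximate symmetry}

We begin by arranging the bubbles in a forest. By \eqref{eq:q} and Lemma~\ref{lem:round}, for $i\ne j$,
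\begin{equation}\label{eq:nested}
\lambda_j\le\lambda_i,\quad|z_i-z_j|\le100\lambda_i\quad\Longrightarrow\quad(\lambda_j/\lambda_i)^a\simeq q_{ij}\le C\min\{e_i,e_j\}.
\end{equation}
We take $\eta$ so small that this forces $\lambda_j\le\lambda_i/1000$. Consider the indices $i\ne j$ with $\lambda_i\ge\lambda_j$ and $z_j\in10B_i$. If there are any, the one with the smallest scale is called the \emph{parent} of $j$. Let $T_i$ consist of $i$ and all its descendants.

\begin{lemma}\label{lem:forest}
Let $l\ne i$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If $l\in T_i$, then $z_l\in11B_i$ and $12B_l\cup\Omega_l\subset12B_i$. In particular, $T_i$ is finite.
\item If $\lambda_l\le\lambda_i$ and $z_l\in9B_i$, then $l\in T_i$.
\item If $\Omega_l$ meets $8B_i$, then $l\in T_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The claims about $z_l$ and $12B_l$ follow by summing a geometric series. Outside $12B_i$ we have $U_l\le Cq_{il}U_i$, whereas $U_l\ge U_i/2$ on $\Omega_l$.

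(ii) Let $m$ be $l$ or an ancestor of $l$, with $m\ne i$ and $\lambda_m\le\lambda_i$. By (i) and \eqref{eq:nested}, $\lambda_m\le\lambda_i/1000$ and $z_m\in10B_i$. So $m$ has a parent, which is either $i$ or has a smaller scale than $i$. The line of ancestors therefore reaches $i$.

(iii) At a point of $\Omega_l\cap8B_i$ we have $U_l\ge U_i/2\ge c\lambda_i^{-a}$. Since $q_{il}$ is small, \eqref{eq:outer} shows that $\lambda_l<\lambda_i$ and $z_l\in9B_i$.
\end{proof}

Let $\mu_i:=\lim_{|x|\to\infty}U_i(x)/G(x)$, a constant multiple of $\lambda_i^a$. Define
\[
W_i:=\sum_{l\in T_i}\delta_l,\qquad\tau_i:=\mu_i\sum_{l\text{ ancestor of }i}w_l(z_i).
\]
Here $i$ is not counted among its own ancestors. The number $\tau_i$ measures their pull on $U_i$. Put $\gamma_1:=\min\{\gamma,\frac1{2a}\}$ and $\beta:=\gamma_1/4$.

\begin{proposition}\label{prop:tree}
There are $A,A'\ge1$ and $\delta_1\in(0,1/A')$, depending only on $n,s,\Lambda$, such that if $12B_i$ is clean and $W_i\le\delta_1$, then
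\[
e_i\le A'W_i,\qquad\tau_i\le AW_i(1+W_i^\beta).
\]
\end{proposition}

\begin{proof}
We argue by induction on the number of elements of $T_i$. Write $i_0:=i$ and $W:=W_{i_0}$. The hypotheses pass to descendants, so the conclusions hold for all $j\in T_{i_0}\setminus\{i_0\}$. In this proof $C$ does not depend on $A$ or $A'$, and $\delta_1$ is chosen last. Set
\[
\theta:=W^{\gamma_1/3},\qquad\omega:=\max_{l\in T_{i_0}}e_l^{\gamma_1}\le\eta^{\gamma_1}.
\]
A path $\Gamma=\{i_0,\dots,i_N\}$, $N\ge0$, is \emph{admissible} if each $i_{m+1}$ is a child of $i_m$ and
\begin{equation}\label{eq:adm}
W_{i_{m+1}}>W/2,\qquad|z_{i_{m+1}}-z_{i_m}|\le\theta\lambda_{i_m},\qquad q_{i_mi_{m+1}}\ge W.
\end{equation}
Given such a path, let $\cJ$ be the set of children of members of $\Gamma$ that are not in $\Gamma$. Then
\begin{equation}\label{eq:Wsum}
W=\delta_\Gamma+\sum_{j\in\cJ}W_j.
\end{equation}
We use Lemma~\ref{lem:tower} and its notation, with $z:=z_{i_N}$. For $i\in\Gamma$ we have $|z-z_i|\le2\theta\lambda_i$ and $LU_i=a\,c_iU_i$, where
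\begin{equation}\label{eq:ci}
c_i(x)=\frac{\lambda_i^2-|x-z_i|^2-2(z_i-z)\cdot(x-z_i)}{\lambda_i^2+|x-z_i|^2}.
\end{equation}
Thus $c_i\le1+2\theta$ everywhere, and $c_i\le-\frac12$ outside $2B_i$.

\smallskip
\noindent\emph{Step I: the subtrees attached to $\Gamma$.}
For $j\in\cJ$ put $S_j:=\Omega_j\cup13B_j$. We claim that if $S_j$ meets $2B_i$ with $i\in\Gamma$, then $i$ is an ancestor of $j$.

By Lemma~\ref{lem:forest} and \eqref{eq:nested}, the only other possibility is that $\lambda_j\ge\lambda_i$ and $|z_i-z_j|\le15\lambda_j$. In that case choose $m$ with $\lambda_{i_{m+1}}\le\lambda_j<\lambda_{i_m}$. Then $i\in T_{i_{m+1}}$, so $|z_{i_{m+1}}-z_j|\le26\lambda_j$ and $|z_j-z_{i_m}|\le27\lambda_{i_m}$. By \eqref{eq:nested},
\[
q_{i_mi_{m+1}}\le Cq_{i_mj}\,q_{ji_{m+1}}\le C(A'W)^2<W.
\]
This contradicts \eqref{eq:adm} and proves the claim.

Let $i\in\Gamma$ be an ancestor of $j$. Since $U_j\ge U_i/2$ on $\Omega_j$, every point of $S_j$ is within $C\sqrt{\lambda_i\lambda_j}\le C\omega\lambda_i$ of $z_j$. Hence $U_i\le(1+C\omega)U_i(z_j)$ on $S_j$. Letting $|x|\to\infty$ in $w_j\le(1+C\omega)U_j$ and using Fatou's lemma, we get $\int_{\Omega_j}f\le(1+C\omega)\mu_j$. By Lemma~\ref{lem:round}(ii), $\int_{13B_j\setminus\Omega_j}f\le C\omega\mu_j$. Therefore
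\begin{equation}\label{eq:Sj}
\int_{S_j}U_if\le(1+C\omega)\mu_jU_i(z_j)\le(1+C\omega)\mu_jw_i(z_j).
\end{equation}
Define $K_j:=\sum_{i\in\Gamma}\int_{S_j\cap2B_i}(c_i)_+U_if$. Summing \eqref{eq:Sj} over the ancestors of $j$ in $\Gamma$ gives
\begin{equation}\label{eq:Kj}
\sum_{i\in\Gamma}\int_{S_j\cap2B_i}U_if\le(1+C\omega)\tau_j,\qquad K_j\le(1+2\theta)(1+C\omega)\tau_j.
\end{equation}

\smallskip
\noindent\emph{Step II: the balance inequality and the bound for $e_{i_0}$.}
Apply Lemma~\ref{lem:neck} with $B=2B_{i_0}$, $K=\Omega\cap2B$ and $b=C\sigma$. Every $\Omega_l$ that meets $2B$ has $l\in T_{i_0}$. It is therefore contained in $\Omega$, or in $\Omega_j\cup12B_j$ for some $j\in\cJ$. So $N_0\subset\cN$. Since also $N_0\subset\Omega^c$, the second inequality in \eqref{eq:pohozaev} gives
\[
\int_{N_1}\sigma f\le C\int_{N_1}u^{p+1}\le C\mathcal E,\qquad\mathcal E:=\delta_\Gamma+\omega M+(A'W)^{1+\gamma}.
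\]
For $i\in\Gamma$, the set $\Omega^c\cap2B_i$ is covered by $N_1$ and the sets $S_j$. Hence the first inequality in \eqref{eq:pohozaev} yields
\begin{equation}\label{eq:balance}
\sum_{i\in\Gamma}\int_{\Omega^c\setminus2B_i}|c_i|U_if\le\sum_{j\in\cJ}K_j+C\mathcal E.
\end{equation}
As $|c_i|\ge\frac12$ in these integrals, \eqref{eq:Kj} and \eqref{eq:balance} give $M\le C\sum_\cJ\tau_j+C\mathcal E$. We absorb $C\omega M$, and use $\sum_\cJ\tau_j\le2AW$ and $(A'W)^{1+\gamma}\le W$. The result is
\begin{equation}\label{eq:M}
M\le CAW.
\end{equation}
The path $\{i_0\}$ is admissible. For it, \eqref{eq:M} and Lemma~\ref{lem:round}(iv) give $e_{i_0}\le C_1AW$. We define $A':=C_1A$, and the first conclusion follows. From now on we know that $\omega\le(A'W)^{\gamma_1}$.

\smallskip
\noindent\emph{Step III: the bound for $\tau_{i_0}$.}
Let $\Gamma$ be a maximal admissible path, and let $l$ be an ancestor of $i_0$. Since $u\ge\frac9{10}(U_l+\sigma)$, the sets $\Omega_l$ and $\Omega$ are disjoint. For $y\in\Omega_l$ we have $U_{i_0}(y)\le2U_l(y)\le C\lambda_l^{-a}$, so $|y-z_{i_0}|\ge c\lambda_{i_0}/\omega$ by \eqref{eq:nested}. At such points \eqref{eq:ci} gives
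\[
|c_{i_0}(y)|U_{i_0}(y)\ge(1-C\omega)\mu_{i_0}G(y-z_{i_0}).
\]
We integrate against $f$ over the disjoint sets $\Omega_l$. By \eqref{eq:balance} and \eqref{eq:M},
\begin{equation}\label{eq:tau}
(1-C\omega)\tau_{i_0}\le\sum_{j\in\cJ}K_j+C_2\delta_\Gamma+C_AW^{1+\gamma_1},
\end{equation}
where $C_A$ depends on $A$. Put $H:=A(1+W^\beta)$. We claim that
\begin{equation}\label{eq:gain}
K_j\le(1-\theta^2/2)HW_j\qquad\text{for all }j\in\cJ.
\end{equation}
If $W_j\le W/2$, then $\tau_j\le A(1+2^{-\beta}W^\beta)W_j$. So \eqref{eq:gain} follows from \eqref{eq:Kj}, because $\theta+\omega=o(W^\beta)$ as $W\to0$.

Suppose $W_j>W/2$. Then $j$ is a child of $i_N$. By \eqref{eq:nested}, the other members of $\Gamma$ satisfy $\sum_{i\ne i_N}U_i(z_j)\le C\omega U_{i_N}(z_j)$. By maximality, the second or the third condition in \eqref{eq:adm} fails for $j$.

If the second fails, then $c_{i_N}\le1-\theta^2+C\omega$ on $S_j$, because $z=z_{i_N}$. Thus \eqref{eq:Sj} gives $K_j\le(1-\theta^2+C\omega)\tau_j$. Since $\omega=o(\theta^2)$, we get \eqref{eq:gain}.

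If the third fails, then $K_j\le C\mu_jU_{i_N}(z_j)\le Cq_{ji_N}\le C_3W_j$. This gives \eqref{eq:gain} once $A\ge2C_3$.

We fix $A:=2\max\{1,C_2,C_3\}$. Combining \eqref{eq:Wsum}, \eqref{eq:tau} and \eqref{eq:gain},
\[
(1-C\omega)\tau_{i_0}\le(1-\theta^2/2)HW+C_AW^{1+\gamma_1}.
\]
Since $\omega+W^{\gamma_1}=o(\theta^2)$, we conclude that $\tau_{i_0}\le HW$ if $\delta_1$ is small.
\end{proof}

For $R\in(0,\infty]$ and $\delta>0$ we introduce the condition
\begin{equation}\label{eq:H}
\int_B|k-1|u^{p+1}+\sum_{z_l\in B,\ \lambda_l\le R}\delta_l\le\delta\qquad\text{for every ball $B$ of radius }R,
\end{equation}
where $B=\R^n$ if $R=\infty$.

\begin{lemma}\label{lem:ball}
Assume \eqref{eq:H} with $\delta\le\delta_1$. Let $B=B(z,r)$ with $15r\le R$, and suppose that $15B$ is clean. Let $\mathcal S:=\{l:z_l\in3B,\ \lambda_l\le r\}$, and let $\cJ$ be the set of members of $\mathcal S$ with no ancestor in $\mathcal S$. Put $N_B:=(B\cap\cN)\setminus\bigcup_\cJ13B_j$. Then
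\begin{equation}\label{eq:ball}
\sum_{j\in\cJ}e_j\le C\delta,\qquad\int_{N_B}u^{p+1}\le C\delta+C\int_{2B\cap\cN}\bigl(r^{-a}\Phi(z,r)\bigr)^{p+1}.
\end{equation}
Moreover, $u\le Cr^{-a}$ on $2B\cap\Omega_l$ for all $l\notin\mathcal S$.
\end{lemma}

\begin{proof}
The sets $T_j$, $j\in\cJ$, are disjoint and cover $\mathcal S$, and $12B_j\subset15B$. So the first bound follows from Proposition~\ref{prop:tree}. By \eqref{eq:outer} and Lemma~\ref{lem:round}(iii), $\sum_{l\notin\mathcal S}U_l\le Cr^{-a}\Phi(z,r)$ in $2B$. This gives the last claim. It also allows us to apply Lemma~\ref{lem:neck} with $K=2B\cap\bigcup_{l\notin\mathcal S}\Omega_l$ and $b=Cr^{-a}\Phi(z,r)$. By Lemma~\ref{lem:forest}(i), $N_0\subset\cN$ and $N_1=N_B$.
\end{proof}

We can now show that the selected bubbles account for all concentration below the scale $R$.

\begin{proposition}\label{prop:nobad}
There is $\delta_2\in(0,\delta_1]$, depending only on $n,s,\Lambda,\kappa,\eta$, such that if \eqref{eq:H} holds with $\delta\le\delta_2$, then no point $(z,\lambda)$ with $\lambda\le R$ is bad.
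\end{proposition}

\begin{proof}
Otherwise there are solutions $u_m$, satisfying \eqref{eq:H} with $R=R_m$ and $\delta=\delta^{(m)}\to0$, each having a bad point of scale at most $R_m$. We may choose this point $(z,\lambda)$ so that no $(y,t)$ with $|y-z|\le m\lambda$ and $t\le\lambda/2$ is bad. If not, we would find a sequence of bad points with bounded centers and scales tending to $0$. By \eqref{eq:lower}, this contradicts the continuity of $u_m$. After translating and dilating, the bad point is $P_0=(0,1)$ and $R_m\ge1$. Then $u_m\ge c\kappa U_{P_0}$, and so $k_m\to1$ locally in measure.

Fix $y$ and apply Lemma~\ref{lem:ball} to $B=B(y,1/30)$, for large $m$. We have $\sum_\cJ e_j\to0$. Moreover $\max_\cJ\lambda_j\to0$. Indeed, otherwise some $P_j$ stays at bounded distance from $P_0$ along a subsequence. Then $q(P_0,P_j)=\Phi_m(P_0)+o(1)\ge\kappa/2$, and $P_0$ is not bad.

On the annulus $1\le|x-z_j|\le2$ we have $U_j\simeq\lambda_j^a\to0$, while $f_m$ is bounded below. Hence $\lambda_j^a\le C'e_j$, with $C'$ independent of $j$ and $m$. The set $E_m:=\bigcup_\cJ(\Omega_j\cup13B_j)$ therefore satisfies
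\[
\int_{E_m}f_m\le C\sum_\cJ\lambda_j^a\to0,\qquad|E_m\cap B|\to0,\qquad\int_{B\setminus E_m}u_m^{p+1}\le C.
\]
The last bound comes from Lemma~\ref{lem:ball}. Thus $(f_m)$ is locally equi-integrable.

Since $\int U_{P_0}f_m\le C$, a subsequence of $u_m=If_m$ converges in $L^1_{\rm loc}$ and almost everywhere to some $v>0$. By Fatou's lemma, $v\in L^{p+1}_{\rm loc}$. By Vitali's theorem, $f_m\to v^p$ in $L^1_{\rm loc}$. Passing to the limit in the equation along a further subsequence,
\[
v=I(v^p)+c_\infty,\qquad c_\infty:=\lim_{\rho\to\infty}\lim_{m\to\infty}\int_{|x|>\rho}Gf_m\ge0.
\]
If $c_\infty>0$, then $I(v^p)=\infty$. So $c_\infty=0$, and $v=U_P$ for some $P$ by Proposition~\ref{prop:CLO}. Since $c_\infty=0$, we also get $\int U_P|f_m-U_P^p|\to0$.

Hence $\Phi_m\to q(\cdot,P)$ locally uniformly. The limit has a strict maximum at $P$. So $\Phi_m$ has local maxima converging to $P$, and these are round for large $m$. By maximality of the family, $d(P,P_i)<2$ for some $i$. On the other hand, $q(P_0,P)\ge\kappa$ gives $d(P_0,P)\le R_1-2$. Thus $P_0$ is not bad, a contradiction.
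\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Here $\Lambda=2$. After a dilation we may assume $\|u\|_{L^\infty}=1$. Then $\lambda_i\ge c$ for all $i$, because $U_i\le2u$. Take $\delta_i:=S\varepsilon$. By Lemma~\ref{lem:round}(iii) and \eqref{eq:q}, the bubbles with center in a ball of radius $R$ and scale at most $R$ satisfy $\sum\lambda_l^a\le CR^a$. So there are at most $CR^a$ of them. Together with \eqref{eq:morrey}, this shows that \eqref{eq:H} holds with $\delta=C\varepsilon R^a$.

We choose $R$ so that $\delta$ is a small constant, at most $\delta_2$. Then all balls of radius at most $R$ are clean. Put
\[
h:=R^{-a}=C\varepsilon/\delta\ge\varepsilon,\qquad\cI_0:=\{i:12\lambda_i\le R\},\qquad\sigma:=\sum_{l\in\cI}U_l.
\]

\smallskip
\noindent\emph{Step I: the bubbles in $\cI_0$ have no descendants.}
Otherwise some $i\in\cI_0$ has a descendant $j$ with $T_j=\{j\}$. Proposition~\ref{prop:tree} gives $e_j\le C\varepsilon$. By \eqref{eq:nested}, $ch\le(\lambda_j/\lambda_i)^a\le C\varepsilon$. This is false if $\delta$ is small. Therefore
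\begin{equation}\label{eq:leaves}
\sum_{j\ne i}q_{ij}\le Ce_i\le C\varepsilon\qquad\text{for all }i\in\cI_0.
\end{equation}

\smallskip
\noindent\emph{Step II: one bubble dominates at each point.}
Let $i,j\in\cI_0$ be distinct. By Step I and Lemma~\ref{lem:forest}(ii), $|z_i-z_j|\ge9\max\{\lambda_i,\lambda_j\}$. Every point is at distance at least $|z_i-z_j|/2$ from one of the two centers. Since the scales are bounded below, $\min\{U_i,U_j\}\le Cq_{ij}$. Let $i(x)\in\cI_0$ maximize $U_i(x)$, with $U_{i(x)}:=0$ if $\cI_0$ is empty. Then
\begin{equation}\label{eq:dominant}
\sum_{j\in\cI_0\setminus\{i(x)\}}U_j(x)\le C\varepsilon,\qquad\sum_{l\notin\cI_0}U_l(x)\le Ch.
\end{equation}
The first bound uses \eqref{eq:leaves}. The second uses \eqref{eq:outer} with $P=(x,R)$, enlarging the constant to cover $\lambda_l>R/12$.

\smallskip
\noindent\emph{Step III: the remainder.}
Put $Z:=\|u-\sigma\|_{L^\infty}+h<\infty$ and $g:=f-\sum_\cI U_l^p$, so that $u-\sigma=Ig$. By \eqref{eq:dominant}, $|u(x)-U_{i(x)}(x)|\le CZ$. Since $u\le1$ and $\varepsilon\le Z$,
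\[
|g(x)|\le CZ\bigl(U_{i(x)}(x)+Z\bigr)^{p-1}.
\]
For $i\in\cI_0$ let $E_i:=\{x:i(x)=i,\ U_i(x)>Z\}$, and let $E_*$ be the complement of their union. We fix $x$ and estimate $I|g|(x)$ in three parts.

On $E_*$ we have $|g|\le CZ^p$. Also $|g|\le f\one_\cN+\sum_l|f\one_{\Omega_l}-U_l^p|$, so Lemma~\ref{lem:round} gives
\[
\int U_P|g|\le\int_\cN U_Pf+C\eta^\gamma\qquad\text{for every }P.
\]
By \eqref{eq:thin} and \eqref{eq:morrey}, $\int_{B(x,r)}|g|$ is at most $C\kappa r^a$ for $r\le R$, and at most $Cr^a$ for $r>R$. Now \eqref{eq:dyadic} yields
\[
I(|g|\one_{E_*})(x)\le C\kappa^{1-1/p}Z+Ch.
\]

On $E_j$ we have $|g|\le CZU_j^{p-1}\le CU_j^p$. So by \eqref{eq:dominant},
\[
\sum_{j\in\cI_0\setminus\{i(x)\}}I(|g|\one_{E_j})(x)\le C\varepsilon.
\]

Finally let $i=i(x)$ and $\rho\ge1$. By \eqref{eq:leaves}, $\int U_i|g|\le e_i+\sum_{l\ne i}q_{il}\le C\varepsilon$. We use the bound $|g|\le CZU_i^{p-1}$ at the points $y\in E_i$ with $|y-z_i|>\rho\lambda_i$ or $|y-x|<\lambda_i/\rho$. At the other points, $G(x-y)\le C\rho^{4a}\lambda_i^{-a}U_i(y)$. This gives
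\[
I(|g|\one_{E_i})(x)\le C\rho^{-2s}Z+C\rho^{4a}\varepsilon.
\]

Adding the three parts and taking the supremum over $x$,
\[
Z\le C\bigl(\kappa^{1-1/p}+\rho^{-2s}\bigr)Z+C\rho^{4a}h.
\]
With $\kappa$ small and $\rho$ large, we obtain $Z\le Ch$. Since $\delta$ is now a fixed constant, $h\le C\varepsilon$. By \eqref{eq:leaves} and \eqref{eq:dominant}, the family $\cI_0$ has all the required properties.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:radial}}
\begin{proof}[Proof of Corollary~\ref{cor:radial}]
Constants may now depend on $C_0$ and $\nu$. Since $\mathcal D\le2C_0$, we may assume that $\varepsilon$ is small. After multiplying $u$ by a constant, $\|k-1\|_{L^\infty}\le\Lambda\varepsilon$. Take the family from Theorem~\ref{thm:main}. All its scales are at least $c$, and some member has $U_i(x_0)\ge c$. Thus $\lambda_i\simeq1$ and $|z_i-x_0|\le C$. Put $z:=z_i$.

By \eqref{eq:mainest}, $\sum_jU_j-\max_jU_j\le C\varepsilon$. So $U_i=\max_jU_j$ wherever $U_i>C\varepsilon$. This holds in the ball $B(z,c\varepsilon^{-1/(2a)})$, and there $|u-U_i|\le C\varepsilon$. Since $U_i$ is radially decreasing about $z$, the first estimate follows.

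Under the decay assumption, $|z|\le C$. For $j\ne i$ put $H_j:=\lambda_j^{-a}$ and $d_j:=\lambda_j+|z_j|$. From $U_j\le2u$ on $B(z_j,\lambda_j)$ we get $H_j\le Cd_j^{-\nu}$. From $q_{ij}\le C\varepsilon$ we get $d_j^{-2a}\le C\varepsilon H_j$. Eliminating $d_j$ gives $H_j\le C\varepsilon^{\nu/(2a-\nu)}$. As this exponent is at most $1$, \eqref{eq:mainest} implies $\|u-U_i\|_{L^\infty}\le C\varepsilon^{\nu/(2a-\nu)}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:integral}}
\begin{proof}[Proof of Theorem~\ref{thm:integral}]
Take $\delta_i:=\int|k-1|U_i^{p+1}+2^{-i}\delta$. Since $\sum U_i\le2u$, condition \eqref{eq:H} holds with $R=\infty$ and $C\delta$ in place of $\delta$. For small $\delta_0$, Proposition~\ref{prop:nobad} shows that every ball is clean. Proposition~\ref{prop:tree} gives $e_i\le C\delta$ for all $i$, which proves \eqref{eq:linear}. Moreover $u=\sum_iw_i+I(f\one_\cN)$ and $|w_i-U_i|\le C\delta^\gamma U_i$. It remains to prove
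\begin{equation}\label{eq:goal}
I(f\one_\cN)\le C\delta^\gamma u.
\end{equation}
This will also show that $\cI$ is not empty.

\smallskip
\noindent\emph{Step I: one bubble dominates at each scale.}
We claim that for every $P$,
\begin{equation}\label{eq:second}
\sum_lq(P,P_l)-\max_lq(P,P_l)\le C\delta^{1/(p+1)}.
\end{equation}
We may take $P=(0,1)$. Write $q_l:=q(P,P_l)$ and $\Sigma:=\sum q_l\le C$. For dyadic $\rho\ge1$, consider the shell of indices with $\rho\le1+\lambda_l+|z_l|<2\rho$. There $q_l\simeq\lambda_l^a\rho^{-2a}$. By Lemma~\ref{lem:round}(iii) at the point $(0,\rho)$, the sum of $q_l$ over the shell is at most $C\rho^{-a}$.

Let $\cJ$ be the family of Lemma~\ref{lem:ball} for $B(0,2\rho)$. Each $l$ in the shell lies in $T_j$ for some $j\in\cJ$. If $l\ne j$, then $q_l\le Cq_{jl}$ by \eqref{eq:nested}. If $l=j$, we use $q_jq_{l'}\le Cq_{jl'}$, which follows from \eqref{eq:lower}, to get $q_j(\Sigma-q_j)\le Ce_j$. So the sum of $q_l(\Sigma-q_l)$ over the shell is at most $C\sum_\cJ e_j\le C\delta$. Consequently
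\[
(\Sigma-\max q_l)^2\le\sum_lq_l(\Sigma-q_l)\le C\sum_\rho\min\{\delta,\rho^{-a}\}\le C\delta\log(1/\delta).
\]
Since $p+1>2$, this proves \eqref{eq:second}.

\smallskip
\noindent\emph{Step II: the energy in the necks.}
Let $B=B(z,r)$ and $P=(z,r)$, and use the notation of Lemma~\ref{lem:ball}. We have $\int_{13B_j\cap\cN}f\le C\delta\lambda_j^a$. Also $\sum_\cJ\lambda_j^a\le C\int_{4B}f$, because $\sum U_j^p\le Cf$. Hence
\begin{equation}\label{eq:charge}
\int_{B\cap\cN}f\le C\int_{N_B}u^p+C\delta\int_{4B}f.
\end{equation}
Let $X:=\sup r^{-a}\int_{B(z,r)\cap\cN}f$, the supremum being over all balls. Then $X\le C\kappa$ by \eqref{eq:thin}. A dyadic decomposition gives $\int_\cN U_Pf\le CX$. Let $l$ maximize $q(P,P_l)$, and omit the corresponding terms if $\cI$ is empty. By \eqref{eq:second},
\[
\Phi(P)=\sum_i\int U_P^pw_i+\int_\cN U_Pf\le2q(P,P_l)+C\delta^{1/(p+1)}+CX.
\]
By \eqref{eq:lower}, $r^{-a}q(P,P_l)\le CU_l$ in $2B$. By Lemma~\ref{lem:round}(ii), $\int_\cN U_l^{p+1}\le C\delta$. So \eqref{eq:ball} becomes
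\[
\int_{N_B}u^{p+1}\le C\delta+CX^{p+1}.
\]
Inserting this in \eqref{eq:charge} and using H\"older's inequality, we get $X\le C\delta^{p/(p+1)}+CX^p$. For small $\kappa$ the last term is absorbed. Therefore $\int_{N_B}u^{p+1}\le C\delta$ for every ball $B$.

\smallskip
\noindent\emph{Step III: conclusion.}
Fix $x$. Multiply \eqref{eq:charge} for $B=B(x,r)$ by $r^{-2a}$, and sum over dyadic $r$. By \eqref{eq:dyadic} and Lemma~\ref{lem:hedberg}(i), with $F=u$, $E_r=N_{B(x,r)}$ and $\epsilon^{p+1}=C\delta$,
\[
I(f\one_\cN)(x)\le C\delta^{\frac{p-1}{p+1}}u(x)+C\delta u(x).
\]
This is \eqref{eq:goal}.
\end{proof}

\section{Consequences, sharpness, and extensions}

\subsection{Two direct consequences}
The first consequence is a quantization of the energy, with a relative error that does not depend on the number of bubbles.

\begin{corollary}\label{cor:energy}
In Theorem~\ref{thm:integral}, let $N\le\infty$ be the number of bubbles. Then
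\[
(1-C\delta^\gamma)SN\le\int ku^{p+1}\le(1+C\delta^\gamma)SN.
\]
\end{corollary}

\begin{proof}
Multiply \eqref{eq:relative} by $f$ and integrate. By \eqref{eq:linear}, $|\int U_if-S|\le C\delta$.
\end{proof}

\begin{corollary}\label{cor:families}
Let $u_m$ solve \eqref{eq:main} with $\Lambda^{-1}\le k_m\le\Lambda$ and $\int|k_m-1|u_m^{p+1}\to0$. Then a subsequence converges in $L^1_{\rm loc}$ to a bubble or to zero.
\end{corollary}

\begin{proof}
Let $P=(0,1)$. By \eqref{eq:relative} and \eqref{eq:second}, there are bubbles $V_m$ with $\int U_P^p|u_m-V_m|\to0$. Every sequence of bubbles has a subsequence converging in $L^1_{\rm loc}$ to a bubble or to zero.
\end{proof}

\subsection{Solutions that do not decay}

\begin{proposition}\label{prop:nodecay}
For every $\varepsilon>0$ there is a bounded solution of \eqref{eq:main} with $\|k-1\|_{L^\infty}\le\varepsilon$ and $\limsup_{|x|\to\infty}u(x)>0$.
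\end{proposition}

\begin{proof}
Choose infinitely many bubbles of scale $1$, so far apart that $Q:=\sum_{i\ne j}q_{ij}$ is small. Put $\sigma:=\sum U_i$ and $w:=\sigma-\max U_i$. As in Step II of the proof of Theorem~\ref{thm:main}, $\sigma$ is bounded. We have
\[
0\le\sigma^p-\sum_iU_i^p\le Cw^p+C\sum_iU_i^{p-1}\min\{w,U_i\}.
\]
By Lemma~\ref{lem:hedberg}, $\|w\|_{L^{p+1}}^2\le CQ$, and the potential of the right-hand side is at most $CQ^{\gamma/2}\sigma$. So $u:=I(\sigma^p)$ satisfies $\sigma\le u\le(1+CQ^{\gamma/2})\sigma$. It solves \eqref{eq:main} with $k=(\sigma/u)^p$.
\end{proof}

\subsection{The power scale and the choice of the norm}
In this subsection $U:=U_{(0,1)}$ and $B:=B(0,1)$.

\begin{proposition}\label{prop:power}
The exponent $1$ in \eqref{eq:mainest} and the exponent $2s/n$ in \eqref{eq:relative} cannot be increased.
\end{proposition}

\begin{proof}
The map $\psi\mapsto I\psi|_B$ is injective on $C_c^\infty(B)$. So we can choose $\psi$ such that $I\psi|_B$ is not a linear combination of the derivatives of $U_P$ with respect to $P$ at $(0,1)$. For small $\varepsilon$, the function $u:=U+\varepsilon I\psi$ solves \eqref{eq:main} with $k=(U^p+\varepsilon\psi)/u^p=1+O(\varepsilon)$. By Taylor's formula in $P$, every bubble $U'$ satisfies $\|u-U'\|_{L^\infty(B)}\ge c\varepsilon$. By the proof of Corollary~\ref{cor:radial}, the maximum in \eqref{eq:mainest} is a single bubble on $B$. This proves the first claim.

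For the second, let $v_t:=I(U^p\one_{tB})$ and $u:=U+v_t$, with $t$ small. Then $v_t\le Ct^{2s}U$, and $u$ solves \eqref{eq:main} with $\frac12\le k\le2$. Moreover
\[
\int|k-1|u^{p+1}\le Ct^n+C\int U^pv_t\le Ct^n.
\]
By the argument of Corollary~\ref{cor:energy}, the family consists of a single bubble $U'$. Suppose that $\|u/U'-1\|_{L^\infty}=o(t^{2s})$ along a sequence $t\to0$. On $B\setminus\frac12B$ we have $v_t\le Ct^n$, so $U'-U=o(t^{2s})$ there. The derivatives of $U_P$ with respect to $P$ are linearly independent on this set. Hence $U'(0)-U(0)=o(t^{2s})$. This contradicts $v_t(0)\ge ct^{2s}$.
\end{proof}

Finally, we show that Corollary~\ref{cor:families}, and hence Theorem~\ref{thm:integral}, fails for every other Lebesgue norm. The example also shows that the factor $\|u\|_{L^\infty}$ in \eqref{eq:mainest} cannot be dropped.

\begin{proposition}\label{prop:Lr}
Let $1<r\le\infty$. There are solutions $u_N$ of \eqref{eq:main}, with $2^{-p}\le k_N\le2$, such that $\|k_N-1\|_{L^r(u_N^{p+1}dx)}\to0$ and $u_N$ converges in $L^1_{\rm loc}$ to a positive function that is not a bubble.
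\end{proposition}

\begin{proof}
Let $\mathcal C:=[0,1]^n$. Fix $t>0$ so small that $I(2^{-p}U^p+t\one_{\mathcal C})\le U/2$. Monotone iteration gives a solution of
\[
u_*=I(u_*^p+t\one_{\mathcal C}),\qquad cU\le u_*\le U/2.
\]
It is not a bubble, since $u_*\ne I(u_*^p)$. Divide $\mathcal C$ into $N$ equal cubes. At the center of each, place a bubble $U_j$ with $\lim_{|x|\to\infty}U_j/G=t/N$. Its scale is of order $N^{-1/a}$, which is $o(N^{-1/n})$. Put
\[
f_N:=u_*^p+\sum_jU_j^p,\qquad u_N:=If_N,\qquad k_N:=f_N/u_N^p.
\]
Let $j=j(x)$ be the index of a center nearest to $x$. The sum $\sum_{l\ne j}U_l$ is a Riemann sum for $tI\one_{\mathcal C}$, and each of its terms is $o(1)U$. So, uniformly in $\R^n$,
\[
u_N=(1+o(1))u_*+U_j,\qquad f_N=(1+o(1))u_*^p+U_j^p.
\]
Hence $2^{-p}\le k_N\le2$, $u_N\to u_*$ in $L^1_{\rm loc}$, and $k_N\to1$ locally in measure.

On $E:=\{U_{j(x)}\le u_*\}$ we have $u_N\le CU$, so $\int_E|k_N-1|u_N^{p+1}\to0$. Outside $E$ we have $|k_N-1|\le Cu_*/U_j$. For $1<r<\frac{p+1}2$ this gives
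\[
\int_{E^c}|k_N-1|^ru_N^{p+1}\le C\sum_j\int U_j^{p+1-r}\le CN^{1-r}\to0.
\]
Since $|k_N-1|\le1$, the claim follows for all finite $r>1$.

For $r=\infty$, note that
\[
|u_N^p-f_N|\le C|k_N-1|U^p\one_E+C\sum_jU_j^{p-1}\min\{1,U_j\}.
\]
Since $\int U_j^p\le C/N$, Lemma~\ref{lem:hedberg}(ii) gives $I|u_N^p-f_N|\le o(1)u_N$. Thus $\tilde u_N:=I(u_N^p)$ satisfies $\tilde u_N/u_N\to1$ uniformly. It solves \eqref{eq:main} with coefficient $(u_N/\tilde u_N)^p$, which tends to $1$ uniformly, and it converges to $u_*$.
\end{proof}

\end{document}
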